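\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{expl}[prop]{Example}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\lct}{\mathrm{lct}}
\newcommand{\vol}{\mathrm{vol}}
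\newcommand{\ord}{\mathrm{ord}}
\newcommand{\hvol}{\widehat{\rm vol}}

\numberwithin{equation}{section}

\title{Effective boundedness in general type MMP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of general type, of dimension $n$ and degree $d$. We prove that all the minimal model programs of $X$ together pass through at most $\exp(d^{C(n)})$ birational models. This is optimal up to the constant $C(n)$. The result extends to log smooth klt pairs of general type with real coefficients. The main step is a polynomial bound for the integral homology classes of the extremal rays that are contracted.
\end{abstract}

\maketitle

\tableofcontents

\emph{All varieties are defined over $\bC$.}

\section{Introduction}

Let $(X,\Delta)$ be a projective klt pair such that $K_X+\Delta$ or $\Delta$ is big. Han, Qi and Zhuang \cite{HQZ25} showed that the Cartier indices, the minimal log discrepancies and the fibers of the extremal contractions are bounded over all runs of the $(K_X+\Delta)$-minimal model program (MMP). From this, Han, Liu and Zhuang \cite{HLZ25} deduced termination for pairs of general type in dimension at most five. Hashizume \cite{Has26} then proved termination in every dimension, with a bound on the number of steps that depends on the pair. See also \cite{LC26} for log canonical pairs.

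To our knowledge, explicit bounds on the number of steps have been available only in dimension at most four. For fourfolds, \cite[Theorem 1.2]{HLZ25} gives the bound $M^M$ with $M=(2N)^9!$, where $N$ bounds certain numerical and topological invariants of the pair. In this article we give a singly exponential bound in every dimension, assuming that $K_X+\Delta$ is pseudo-effective. It bounds the total number of models in all MMPs, and for that quantity it has the right order of growth.

\subsection{The number of models}

Throughout, $X$ is a smooth projective variety of dimension $n\ge 2$ and $H$ is a very ample divisor on $X$. We set $d=H^n$ and $\rho=\rho(X)$. We write $e$ for the absolute value of the discriminant of the form $(a,b)\mapsto a\cdot b\cdot H^{n-2}$ on $H^2(X,\bZ)/\mathrm{torsion}$. It is nonzero by the hard Lefschetz theorem. The letter $C$ denotes a constant that depends only on $n$ and may change from one formula to the next.

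A \emph{model} of $X$ is a birational contraction $\varphi\colon X\dashrightarrow Y$ to a normal projective $\bQ$-factorial variety, taken up to isomorphisms compatible with $\varphi$. We count the $(K_X+\Delta)$-\emph{negative} models (Section \ref{ss:notation}). They include every variety that occurs in some $(K_X+\Delta)$-MMP, and every log terminal model of $(X,\Delta)$.

For a real number $N\ge 2$, we say that $(X,\Delta)$ has \emph{size at most $N$} if it is log smooth, the coefficients of $\Delta$ are real numbers in $[0,1-\frac1N]$, and
\[
\vol(D)\ge \frac1N \quad\text{and}\quad D\cdot H^{n-1}\le N
\qquad\text{for $D=K_X+\Delta$ or for $D=\Delta$.}
\]
These are the hypotheses of the explicit index bounds in \cite[Corollaries 3.18 and 3.20]{HQZ25}, except that $N\Delta$ need not be integral.

\begin{thm}\label{main:models}
Let $(X,\Delta)$ be a pair of size at most $N$ such that $K_X+\Delta$ is pseudo-effective. Then the number of $(K_X+\Delta)$-negative models of $X$ is at most
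\[
\min\left\{(eN)^{C\rho^2},\ \exp(N^C)\right\}.
\]
In particular, this bounds the number of steps in every $(K_X+\Delta)$-MMP and the number of log terminal models of $(X,\Delta)$.
\end{thm}

The second bound involves no topological invariants, and neither bound involves the denominators of the coefficients. Every projective $\bQ$-factorial klt pair with $K_X+\Delta$ or $\Delta$ big has a log resolution of finite size whose negative models include those of the pair. So in the pseudo-effective case Theorem \ref{main:models} is a quantitative strengthening of \cite[Theorems 1.1 and 1.2]{HQZ25} and of the termination theorem of \cite{Has26}. The new content is the estimate; we claim no novelty for finiteness itself. For earlier bounds on the number of minimal models, see \cite{CL14,MST20}.

\begin{cor}\label{main:degree}
A smooth projective $n$-fold of general type and of degree $d$ has at most $\exp(d^C)$ models in all its MMPs together.
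\end{cor}

There are such varieties of arbitrarily large degree with at least $\exp(d^{1/n}/C)$ models (Example \ref{ex:blowup}). Thus only the value of $C$ can be improved.

Bigness enters the proof only through a lower bound for a log canonical threshold. Without bigness we obtain the following.

\begin{thm}[see Theorem \ref{thm:count}]\label{main:nonbig}
Let $(X,\Delta)$ be a klt pair such that $K_X+\Delta$ is pseudo-effective, and let $0<c\le 1$. Consider the $(K_X+\Delta)$-negative models $\varphi\colon X\dashrightarrow Y$ such that $(Y,\varphi_*(\Delta+cG))$ is klt for all $0\le G\sim_\bR H$. Their number is at most
\[
2^\rho\left((2n/c)^{2n+3}\sqrt{de}\right)^{3\rho^2}.
\]
\end{thm}

The same count shows that the minimal models of a Calabi--Yau manifold, which may be infinite in number, have polynomial growth. The cone conjecture is not assumed.

\begin{cor}\label{main:CY}
Assume that $K_X\sim_\bQ 0$ and let $N\ge 2$. There are at most $(eN)^{C\rho^2}$ minimal models $\varphi\colon X\dashrightarrow Y$ such that $\varphi_*D$ is nef for some $\bR$-divisor $D$ with $D-H$ big and $D\cdot H^{n-1}\le N$.
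\end{cor}

\subsection{Extremal rays}

An extremal ray on a model of $X$ determines a ray in $N_1(X)_\bR\subseteq H_2(X,\bR)$. If it is spanned by a curve, we call its primitive integral generator $\gamma$ the \emph{class} of the ray. We measure $\gamma$ by the norm
\[
\|\gamma\|=\max\{D\cdot\gamma \mid H+D \text{ and } H-D \text{ are nef}\},
\]
which equals the degree when $\gamma$ is an effective class on $X$. The next result does not require $K_X+\Delta$ to be pseudo-effective.

\begin{thm}[see Theorem \ref{thm:rays}]\label{main:rays}
Let $(X,\Delta)$ be a pair of size at most $N$.
\begin{enumerate}
\item The class $\gamma$ of any flipping or divisorial ray in any $(K_X+\Delta)$-MMP satisfies $\|\gamma\|\le N^C$.
\item If $N\Delta$ is integral, then the scaling numbers of the birational steps of a $(K_X+\Delta)$-MMP with scaling of $H$ take at most $N^C$ values.
\end{enumerate}
\end{thm}

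The proof starts from the local volume estimate of \cite{HQZ25}, which bounds the Cartier index at each point by a power of $N$. The global index is a least common multiple of the local ones, so using it would cost an exponential. We avoid this by a vanishing argument that needs only the local indices (Lemma \ref{lem:index}). Applying it on \emph{both} sides of a flip, for a varying boundary, bounds $\gamma$ in every direction.

To count models, we run from each of them an MMP with scaling of a general divisor towards a common end. This MMP can be retraced from the order in which a line meets the hyperplanes $\gamma^\perp$, and there are few possible orders. The picture of walls and chambers is that of \cite{Sho96,BCHM}. We use no result of \cite{Has26,LC26}.

Three things are not proved here. First, the examples in Section \ref{ss:examples} have MMPs of only polynomial length. We do not know whether the length of a single MMP is always at most $N^C$, although Theorem \ref{main:rays}(2) is a step in that direction. Second, we do not count models when $K_X+\Delta$ is not pseudo-effective. Third, Theorem \ref{main:nonbig} does not give termination without bigness, since we cannot bound $c$ from below in that case.

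\subsection{Outline of the article}
Section \ref{sec:prelim} fixes notation and recalls what we need from \cite{HQZ25}. Theorem \ref{main:rays} is proved in Section \ref{sec:rays}. The remaining results are proved in Section \ref{sec:models}. The appendix bounds $\rho$ and $e$ in terms of $d$.

\section{Preliminary}\label{sec:prelim}

\subsection{Notation and conventions}\label{ss:notation}

Our terminology is that of \cite{KM98}. A \emph{fibration} is a projective surjective morphism of normal varieties with connected fibers. We use the cone theorem, the existence of klt flips \cite[Corollary 1.4.1]{BCHM}, and the base point free theorem for $\bR$-divisors \cite[Theorem 3.9.1]{BCHM}. The last says that a nef $\bR$-divisor $L$ on a projective $\bQ$-factorial klt pair $(Y,B)$ is semiample if $aL-(K_Y+B)$ is nef and big for some $a>0$.

Let $\varphi\colon X\dashrightarrow Y$ be a model. For an $\bR$-divisor $D$ on $X$ we write $D_Y=\varphi_*D$. Let $p\colon W\to X$ and $q\colon W\to Y$ be a common resolution. The model is \emph{$D$-negative} if $p^*D-q^*D_Y$ is effective and its support contains the strict transform of every $\varphi$-exceptional divisor. This condition is unchanged if $D$ is replaced by $D'\sim_\bR\mu D$ with $\mu>0$. Comparing discrepancies gives the following (cf.\ \cite[Lemma 2.13]{HQZ25}).

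\begin{lem}\label{lem:transfer}
Let $Y$ be a $D$-negative model. If $(X,\Gamma)$ is a klt pair with $K_X+\Gamma\sim_\bR\mu D$ for some $\mu>0$, then $(Y,\Gamma_Y)$ is klt. \qed
\end{lem}

Suppose that $D$ is pseudo-effective. The exceptional divisors of a $D$-negative model are then components of the negative part $N_\sigma(D)$, which has at most $\rho$ components \cite[Chapter III]{Nak04}. Hence:

\begin{lem}\label{lem:exceptional}
If $D$ is pseudo-effective, there are at most $2^\rho$ possibilities for the set of exceptional divisors of a $D$-negative model. \qed
\end{lem}

Numerical and homological equivalence agree for rational $1$-cycles on $X$, so $N_1(X)_\bQ\subseteq H_2(X,\bQ)$. We set
\[
\Lambda=\{\gamma\in N_1(X)_\bQ\mid \alpha\cdot\gamma\in\bZ\text{ for all }\alpha\in H^2(X,\bZ)\}.
\]
This is a lattice of rank $\rho$. If $\gamma\in\Lambda$ is primitive, then $\alpha\cdot\gamma=1$ for some $\alpha\in H^2(X,\bZ)$.

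For a model $Y$, the map $\varphi_*\colon N^1(X)_\bQ\to N^1(Y)_\bQ$ is surjective. Through its dual we regard $N_1(Y)_\bQ$ as a subspace of $N_1(X)_\bQ$. Thus $D\cdot\Sigma=D_Y\cdot\Sigma$ for a divisor $D$ on $X$ and a curve $\Sigma\subseteq Y$. If $f\colon Y\to Z$ is a fibration with $\rho(Y/Z)=1$, its \emph{class} is the primitive element of $\Lambda$ on the ray spanned by the contracted curves. If $f$ is a flipping contraction of class $\gamma$, then the flip $Y^+\to Z$ has class $-\gamma$.

\subsection{Local volume}

We need three facts about the local volume $\hvol(y,Y)$ of a closed point $y$ on a klt variety $Y$ of dimension $n$.

\begin{thm}\label{thm:localvol}
\begin{enumerate}
\item \cite[Proposition 3.3]{HQZ25} Let $V_\bullet$ be a graded linear series of an $\bR$-Cartier divisor on $Y$ such that $|V_m|$ is birational for $m\gg0$. If $(Y,\frac{c}{m}G)$ is log canonical for all $m\ge1$ and all $G\in|V_m|$, then $\hvol(y,Y)\ge c^n\vol(V_\bullet)$.
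\item \cite[Corollary 1.4]{XZ21} The Cartier index at $y$ of any $\bQ$-Cartier Weil divisor is at most $n^n/\hvol(y,Y)$.
\item (see \cite{LX18}) The local volume depends only on the completed local ring. In particular, it is invariant under \'etale morphisms.
\end{enumerate}
\end{thm}

\subsection{Mild models}

The following definition isolates the property of a general type MMP that we use. It is adapted from the admissible linear series of \cite{HQZ25}.

\begin{defn}
Let $B\ge0$ be an $\bR$-divisor on $X$ and let $0<c\le1$. A model $Y$ of $X$ is \emph{$(B,c)$-mild} if $(Y,B_Y+cG_Y)$ is klt for every $\bR$-divisor $0\le G\sim_\bR H$ on $X$.
\end{defn}

\begin{lem}\label{lem:mild}
Let $Y$ be a $(B,c)$-mild model.
\begin{enumerate}
\item We have $\hvol(y,Y)\ge c^n$ for every closed point $y\in Y$.
\item Any $(K_Y+B_Y+cH_Y)$-flip or divisorial contraction of $Y$ is $(B,c)$-mild.
\end{enumerate}
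\end{lem}

\begin{proof}
Since $Y$ is $\bQ$-factorial, the pairs $(Y,cG_Y)$ are klt. Part (1) is Theorem \ref{thm:localvol}(1) for the series $V_m=H^0(X,mH)\subseteq H^0(Y,mH_Y)$, whose volume is $d\ge1$. For (2), the given step is a step of the MMP of each of the klt pairs $(Y,B_Y+cG_Y)$.
\end{proof}

\begin{lem}\label{lem:size}
Let $(X,\Delta)$ be a pair of size at most $N$, and let $c=(4nN^{n+2})^{-1}$. Then $d\le N^3$. Moreover, there are $B\ge0$ and $\mu>0$ such that
\[
K_X+B+cH\sim_\bR\mu(K_X+\Delta)
\]
and every $(K_X+\Delta)$-negative model is $(B,c)$-mild.
\end{lem}

\begin{proof}
Let $D\in\{K_X+\Delta,\Delta\}$ be as in the definition of size. By Fujita approximation \cite[Section 11.4]{Laz04}, there are a birational morphism $\pi\colon X'\to X$ and a nef $\bQ$-divisor $A$ such that $\pi^*D-A$ is pseudo-effective and $A^n$ is as close to $\vol(D)$ as we wish. Write $H$ also for $\pi^*H$. Then $A\cdot H^{n-1}\le N$, and the sequence $A^i\cdot H^{n-i}$ is log concave. Hence
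\[
A^n\le N^n/d^{n-1}\qquad\text{and}\qquad A^{n-1}\cdot H\le N^{n-1}.
\]
In the limit, the first inequality gives $d^{n-1}\le N^{n+1}$, so $d\le N^3$.

Now choose $A$ with $A^n>\frac1{2N}$ and set $s=(2nN^n)^{-1}$. Then $A^n>ns\,A^{n-1}\cdot H$, so $A-sH$ is big by Siu's criterion \cite[Theorem 2.2.15]{Laz04}. Thus $D\sim_\bR F+sH$ for some $F\ge0$.

Let $0\le G\sim_\bR H$. The divisor $F+sG$ has degree at most $N$, hence multiplicity at most $N$ at every point. For a log smooth pair with coefficients at most $1-\frac1N$, we have $\lct_x(X,\Delta;\Gamma)\ge (N\cdot\mult_x\Gamma)^{-1}$ for every $\Gamma\geq 0$ \cite[Lemma 2.7]{HQZ25}. So $(X,\Delta+\eta(F+sG))$ is klt for $\eta=(2N^2)^{-1}$. Note that $c=\eta s$.

If $D=K_X+\Delta$, take $B=\Delta+\eta F$ and $\mu=1+\eta$. If $D=\Delta$, take $B=(1-\eta)\Delta+\eta F$ and $\mu=1$. In both cases $(X,B+cG)$ is klt for all $G$, and Lemma \ref{lem:transfer} completes the proof.
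\end{proof}

\section{Boundedness of extremal rays}\label{sec:rays}

The aim of this section is the following more precise form of Theorem \ref{main:rays}(1).

\begin{thm}\label{thm:rays}
Let $Y$ be a $(B,c)$-mild model of $X$. Let $f\colon Y\to Z$ be a birational $(K_Y+B_Y+cH_Y)$-negative extremal contraction, of class $\gamma$. Then
\[
\|\gamma\|\le 2(n/c)^{2n+1}.
\]
\end{thm}

We derive it from a one-sided estimate.

\begin{prop}\label{prop:onesided}
Let $Y$ be a model of $X$ and let $\Theta\ge0$ be an $\bR$-divisor on $X$ such that $(Y,\Theta_Y)$ is klt. Assume that $\hvol(y,Y)\ge c^n$ for all closed points $y\in Y$. Let $f\colon Y\to Z$ be a birational fibration with $\rho(Y/Z)=1$, of class $\gamma$. Then
\[
-(K_X+\Theta)\cdot\gamma\le n(n/c)^{2n}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:rays} assuming Proposition \ref{prop:onesided}]
Set $Q=n(n/c)^{2n}$. We must show that $\|\gamma\|\le2Q/c$.

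Suppose first that $f$ contracts a divisor $E$. An ample divisor on $X$ is $\bR$-linearly equivalent to an effective divisor that does not contain $E$, and $E$ is covered by contracted curves. So $\gamma$ is nonnegative on the nef cone of $X$, which gives $\|\gamma\|=H\cdot\gamma$. By Lemma \ref{lem:mild}(1) we may apply Proposition \ref{prop:onesided} with $\Theta=B$. We get
\[
cH\cdot\gamma<-(K_X+B)\cdot\gamma\le Q.
\]

Suppose next that $f$ is small, with flip $Y^+\to Z$. By Lemma \ref{lem:mild}(2), the model $Y^+$ is also $(B,c)$-mild. Let $D$ be an $\bR$-divisor such that $H+D$ and $H-D$ are ample. Choose effective divisors $A_1\sim_\bR\frac12(H+D)$ and $A_2\sim_\bR\frac12(H-D)$. Since $A_1+A_2\sim_\bR H$, each $cA_i$ defines a klt pair on both $Y$ and $Y^+$. Apply Proposition \ref{prop:onesided} to $Y\to Z$, of class $\gamma$, and to $Y^+\to Z$, of class $-\gamma$. This gives
\[
|(K_X+cA_i)\cdot\gamma|\le Q\qquad(i=1,2).
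\]
Subtracting, we obtain $c\,|D\cdot\gamma|\le2Q$. By continuity, this remains true when $H+D$ and $H-D$ are only nef.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:rays} assuming Proposition \ref{prop:onesided}]
Part (1) follows from Lemma \ref{lem:size} and Theorem \ref{thm:rays}. For (2), a step of class $\gamma$ has scaling number
\[
\lambda=\frac1N\cdot\frac{-N(K_X+\Delta)\cdot\gamma}{H\cdot\gamma}.
\]
The denominator $H\cdot\gamma$ is a positive integer, at most $N^C$ by (1). The numerator is determined by the integers $K_X\cdot\gamma$ and $N\Delta\cdot\gamma$; when $N$ is an integer, it is itself a positive integer, at most $N^C$ by Proposition \ref{prop:onesided} with $\Theta=\Delta$. For general $N$, the same proposition places the numerator in $(0,N^C]$, so it suffices to bound $|K_X\cdot\gamma|$. The divisors $K_X+(n+1)H$ and $(d-n-2)H-K_X$ are nef, by the cone theorem and by generic projection to a hypersurface, respectively. Hence $|K_X\cdot\gamma|\le(d+n+1)\|\gamma\|\le N^C$.
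\end{proof}

The rest of this section proves Proposition \ref{prop:onesided}.

\subsection{Divisibility of the anticanonical class}

The next lemma is a version for Weil divisors of the Hilbert polynomial argument of Kobayashi and Ochiai \cite{KO73}. The device of creating a non-klt center inside a fiber comes from the effective base point free theorems \cite{Kol93,AW93}.

\begin{lem}\label{lem:index}
Let $(Y,\Theta)$ be a klt pair of dimension $n$, let $f\colon Y\to Z$ be a birational fibration, and let $z\in Z$ be a closed point with $\dim f^{-1}(z)>0$. Let $L$ be an $f$-ample $\bQ$-Cartier Weil divisor whose Cartier index at each point of $Y$ is at most the integer $R$. If $-(K_Y+\Theta)\equiv_Z aL$, then $a\le nR^2$.
\end{lem}

\begin{proof}
We may assume that $a>0$ and that $Z$ is affine.

\emph{Step 1. A recurrence.} The graded $\cO_Y$-algebra $\cA=\bigoplus_{m\in\bZ}\cO_Y(mL)$ is finitely generated, since $L$ is $\bQ$-Cartier. Let $\cF=\bigoplus_m\cF_m$ be a finitely generated graded $\cA$-module supported in $f^{-1}(z)$, and set $\chi_\cF(m)=\chi(Y,\cF_m)$. Let $\tau$ be the shift operator $(\tau\chi)(m)=\chi(m+1)$, and let
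\[
\Pi=\prod_{k=1}^R(\tau^k-1).
\]
We claim that $\Pi^{s+1}\chi_\cF=0$ whenever $\dim\Supp(\cF)\le s$.

We use induction on $s$. The case $s=-1$, where $\cF=0$, is trivial. Some product of the ideals of the components of $\Supp(\cF)$ annihilates $\cF$. By additivity, we may therefore assume that $\cF$ is annihilated by the ideal of an irreducible subvariety $V$ of dimension at most $s$.

Let $k\le R$ be the Cartier index of $L$ at the generic point $\xi$ of $V$. Let $u$ be a rational function that generates $\cO_Y(kL)$ at $\xi$, so that $u$ is a unit of $\cA_\xi$. The ideal $I=\{h\in\cO_Y\mid hu\in\cO_Y(kL)\}$ is trivial at $\xi$. The two maps of graded $\cA$-modules
\[
I\otimes\cF\to\cF,\quad h\otimes x\mapsto hx,
\qquad\qquad
I\otimes\cF\to\cF(k),\quad h\otimes x\mapsto(hu)x
\]
are therefore isomorphisms at $\xi$. Their kernels and cokernels have support of dimension less than $s$. By induction $\Pi^s$ annihilates $(\tau^k-1)\chi_\cF$, and the claim follows.

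\emph{Step 2. A module with many vanishing Euler characteristics.} Let $\pi\colon W\to Y$ be a log resolution of $\Theta$, $L$ and $\mathfrak m_z\cO_Y$, and write $\mathfrak m_z\cO_W=\cO_W(-F)$. For $t\ge0$, set
\[
A_t=K_W-\pi^*(K_Y+\Theta)-tF,\qquad
\cJ_m(t)=\pi_*\cO_W(\lceil A_t+m\pi^*L\rceil).
\]
Since $(Y,\Theta)$ is klt, we have $\cJ_m(t)\subseteq\cJ_m(0)=\cO_Y(mL)$. If $m>-a$, then
\[
A_t+m\pi^*L-K_W\equiv_Z(m+a)\pi^*L-tF
\]
is nef and big over $Z$ and over $Y$. Kawamata--Viehweg vanishing and the Leray spectral sequence give
\begin{equation}\label{eq:vanishing}
H^i(Y,\cJ_m(t))=0\qquad\text{for } i>0,\ m>-a,\ t\ge0.
\end{equation}

Fix the value $t>0$ for which the smallest coefficient of $A_t$ is $-1$. Let $V\subseteq f^{-1}(z)$ be the reduced union of the images of the components with coefficient $-1$. It is nonempty. Let $h$ be a nonzero local section of $\cO_Y(mL)$, with divisor $G=\mathrm{div}(h)+mL\ge0$. Then $h$ lies in $\cJ_m(t)$ if and only if $\lceil A_t+\pi^*G\rceil\ge0$, that is, if and only if $\Supp(G)$ contains $V$. In particular, $\bigoplus_m\cJ_m(t)$ is an ideal of $\cA$. The quotient $\cF$ is supported on $V$, and $\cF_0=\cO_V$.

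By \eqref{eq:vanishing}, for $m>-a$ the sheaf $\cF_m$ has no higher cohomology, and the map $H^0(Y,mL)\to H^0(Y,\cF_m)$ is surjective. If $m<0$, every effective divisor $G\sim mL$ contains all curves in $f^{-1}(z)$. This fiber is connected and of positive dimension, so $G$ contains the whole fiber, and the above map is zero. We conclude that
\[
\chi_\cF(m)=0\quad\text{for }-a<m<0,\qquad \chi_\cF(0)=h^0(\cO_V)>0.
\]

By Step 1, $\chi_\cF$ is annihilated by $\Pi^n$, a monic polynomial in $\tau$ of degree $\ell=nR(R+1)/2$. If $a>\ell$, then $\chi_\cF$ vanishes at $-\ell,\dots,-1$, and hence at $0$. This is a contradiction, so $a\le\ell\le nR^2$.
\end{proof}

\subsection{Integral cohomology classes}

There need not be an integral divisor on $X$ of degree one on a given primitive class $\gamma\in\Lambda$. The next lemma supplies one \'etale locally over $Z$. The exponential sequence is used in the same way in \cite[Section 12.1]{KM92} and \cite[Section 4.1]{HQZ25}.

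\begin{lem}\label{lem:etale}
Let $Y$ be a model of $X$ and let $f\colon Y\to Z$ be a fibration. Assume that $-(K_Y+\Theta_Y)$ is $f$-ample for some klt pair $(Y,\Theta_Y)$. Let $\alpha\in H^2(X,\bZ)$, and let $D$ be a $\bQ$-divisor on $X$ that has the same degree as $\alpha$ on every curve. Then every closed point $z\in Z$ has an \'etale neighborhood $Z'\to Z$ such that the pullback of $D_Y$ to $Y'=Y\times_ZZ'$ is $\bQ$-linearly equivalent to an integral Weil divisor.
\end{lem}

\begin{proof}
Let $p\colon W\to X$ and $q\colon W\to Y$ be a common resolution, and let $g=f\circ q$. The variety $Y$ has rational singularities, so Kawamata--Viehweg vanishing gives $R^ig_*\cO_W=0$ for $i>0$. By the exponential sequence, the first Chern class identifies the group of germs of analytic line bundles along the fiber $W_z$ with $H^2(W_z,\bZ)$.

Take the germ whose class is $p^*\alpha|_{W_z}$. Its restrictions to the infinitesimal neighborhoods of $W_z$ are algebraic by GAGA. By Grothendieck's existence theorem and Artin approximation \cite{Art69}, there are an \'etale neighborhood $Z'$ of $z$ and a line bundle $\cL$ on $W'=W\times_ZZ'$ with $c_1(\cL|_{W_z})=p^*\alpha|_{W_z}$.

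Choose $k>0$ such that $kD$ is integral. The line bundle $\cN=\cL^{\otimes k}(-kp^*D)$ has degree zero on every curve in $W_z$. A power of a numerically trivial line bundle on a projective scheme is algebraically equivalent to zero. So after replacing $k$ by a multiple we have $c_1(\cN|_{W_z})=0$, and $\cN$ is analytically trivial near $W_z$. It follows that the direct image of $\cN$ on $Z'$ is invertible near $z$, and that its pullback maps isomorphically to $\cN$ near $W_z$.

After shrinking $Z'$, we thus have $\cL\sim_\bQ p^*D$ on $W'$. Since $X\dashrightarrow Y$ is a birational contraction, $q_*p^*D=D_Y$. The pushforward to $Y'$ of a divisor of $\cL$ is the required Weil divisor.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:onesided}]
Set $a=-(K_X+\Theta)\cdot\gamma$. We may assume that $a>0$, so that $-(K_Y+\Theta_Y)$ is $f$-ample. Choose $\alpha\in H^2(X,\bZ)$ with $\alpha\cdot\gamma=1$. Let $D$ be a $\bQ$-divisor that defines the same linear form as $\alpha$ on $N_1(X)_\bQ$. Since $\rho(Y/Z)=1$, the divisor $D_Y$ is $f$-ample and $-(K_Y+\Theta_Y)\equiv_ZaD_Y$.

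Choose $z\in Z$ with $\dim f^{-1}(z)>0$. Lemma \ref{lem:etale} gives a connected \'etale neighborhood $Z'$ of $z$ and a Weil divisor $L$ on $Y'$ that is $\bQ$-linearly equivalent to the pullback of $D_Y$. In particular, $L$ is $\bQ$-Cartier. By Theorem \ref{thm:localvol}(2) and (3), its Cartier index at each point is at most $R=\lfloor(n/c)^n\rfloor$. Lemma \ref{lem:index}, applied to $Y'\to Z'$, gives $a\le nR^2$.
\end{proof}

\section{Boundedness of the number of models}\label{sec:models}

In this section we prove the following estimate, which implies the remaining results of the introduction.

\begin{thm}\label{thm:count}
Let $B\ge0$ and $0<c\le1$ be such that $K_X+B+cH$ is pseudo-effective. Let $\cE$ be a finite set of prime divisors on $X$. Then the number of $(B,c)$-mild models whose set of exceptional divisors is $\cE$ is at most $\Omega^{3\rho^2}$, where
\[
\Omega=(2n/c)^{2n+3}\sqrt{de}.
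\]
\end{thm}

\begin{proof}[Proof of Theorems \ref{main:models} and \ref{main:nonbig} assuming Theorem \ref{thm:count}]
Theorem \ref{main:nonbig} is the case $B=\Delta$, summed over the at most $2^\rho$ sets $\cE$ allowed by Lemma \ref{lem:exceptional}.

For Theorem \ref{main:models}, take $B$ and $c$ from Lemma \ref{lem:size}. The same argument bounds the number of negative models by
\[
2^\rho\left((8n^2N^{n+2})^{2n+3}\sqrt{N^3e}\right)^{3\rho^2}\le(eN)^{C\rho^2}.
\]
Since $d\le N^3$, Proposition \ref{prop:disc} shows that $\rho$ and $\log e$ are at most $N^C$. This gives the bound $\exp(N^C)$. Finally, the models in a single MMP are pairwise distinct, because each step increases some discrepancy and decreases none.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main:degree}]
A smooth curve section of $X$ has genus at most $(d-1)(d-2)/2$, so $K_X\cdot H^{n-1}\le d^2$. By \cite{HM06,Tak06}, we have $\vol(K_X)\ge1/C$. Thus $(X,0)$ has size at most $Cd^2$. As $d\geq 2$, the result follows from Theorem \ref{main:models}.
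\end{proof}

\begin{proof}[Proof of Corollary \ref{main:CY} assuming Theorem \ref{thm:count}]
Let $Y$ and $D$ be as in the statement. Write $D\sim_\bR F+H$ with $F\ge0$; in particular $d\le N$. The map $X\dashrightarrow Y$ is small and $D_Y$ is nef, so $Y$ is $D$-negative by the negativity lemma. For $0\le G\sim_\bR H$, the divisor $F+G$ has multiplicity at most $N$ everywhere. Hence $(X,\frac1{2N}(F+G))$ is klt. By Lemma \ref{lem:transfer}, the model $Y$ is $(0,\frac1{2N})$-mild. Now apply Theorem \ref{thm:count} with $\cE=\emptyset$.
\end{proof}

\subsection{Counting classes}

To turn Theorem \ref{thm:rays} into a bound on the number of rays, we show that $\Lambda$ has no very short vectors. For this we need a supply of nef classes.

\begin{lem}\label{lem:hodge}
Let $D$ be an $\bR$-divisor on $X$ with $D\cdot H^{n-1}=0$, and set $w=-D^2\cdot H^{n-2}\ge0$. Then $n\sqrt{dw}\,H+D$ and $n\sqrt{dw}\,H-D$ are nef.
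\end{lem}

\begin{proof}
Let $\nu\colon\Sigma\to X$ be the normalization of an irreducible curve of degree $\delta$. Let $W$ be the blowup of $X\times\Sigma$ along the graph of $\nu$, with exceptional divisor $E$. We keep the notation for divisors pulled back from $X$, and write $h$ for the pullback of $\nu^*H$ from $\Sigma$. The diagonal of a projective space is cut out by forms of bidegree $(1,1)$, so $M=H+h-E$ is base point free.

By the Hodge index theorem, the form $\langle x,y\rangle=x\cdot y\cdot M^{n-1}$ on $N^1(W)_\bR$ has at most one positive eigenvalue. The center of the blowup is a curve, so for divisors $D_1,D_2$ on $X$ we have
\begin{align*}
\langle D_1,D_2\rangle&=(n-1)\delta\,(D_1\cdot D_2\cdot H^{n-2}),\\
\langle D_1,M\rangle&=n\delta\,(D_1\cdot H^{n-1})-D_1\cdot\Sigma.
\end{align*}
In particular $\langle H,H\rangle=(n-1)\delta d>0$, and the form is negative semidefinite on $H^\perp$.

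We have $D\in H^\perp$ and $\langle D,D\rangle=-(n-1)\delta w$. Let $M'$ be the orthogonal projection of $M$ to $H^\perp$. Then $\langle D,M'\rangle=-D\cdot\Sigma$. Since $\langle M,M\rangle\ge0$,
\[
-\langle M',M'\rangle\le\frac{\langle H,M\rangle^2}{\langle H,H\rangle}
=\frac{\delta(nd-1)^2}{(n-1)d}\le\frac{n^2\delta d}{n-1}.
\]
The Cauchy--Schwarz inequality now gives $(D\cdot\Sigma)^2\le n^2\delta^2dw$, as required.
\end{proof}

\begin{lem}\label{lem:lattice}
Every nonzero $\gamma\in\Lambda$ satisfies $\|\gamma\|\ge(n\sqrt{de})^{-1}$. Consequently, for $T>0$,
\[
\#\{\gamma\in\Lambda\mid\|\gamma\|\le T\}\le(1+2nT\sqrt{de})^\rho.
\]
\end{lem}

\begin{proof}
If $H\cdot\gamma\ne0$, then $\|\gamma\|\ge1$. So assume that $H\cdot\gamma=0$.

By the Hodge index theorem, multiplication by $H^{n-2}$ maps $N^1(X)_\bQ$ isomorphically onto $N_1(X)_\bQ$. Let $D$ be a $\bQ$-divisor with $D\cdot H^{n-2}=e\gamma$. The integer $e$ annihilates the cokernel of the map from $H^2(X,\bZ)/\mathrm{torsion}$ to its dual, so the cohomology class of $D$ is integral. Moreover $D\cdot H^{n-1}=0$. Therefore
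\[
w=-D^2\cdot H^{n-2}=-e\,(D\cdot\gamma)
\]
is a positive integer multiple of $e$. By Lemma \ref{lem:hodge},
\[
\|\gamma\|\ge\frac{|D\cdot\gamma|}{n\sqrt{dw}}=\frac{\sqrt w}{ne\sqrt d}\ge\frac1{n\sqrt{de}}.
\]

For the second statement, set $r=(2n\sqrt{de})^{-1}$. The open balls of radius $r$ around the lattice points in question are disjoint and lie in the ball of radius $T+r$. Comparing volumes gives the result.
\end{proof}

\subsection{Retracing an MMP with scaling}

\begin{proof}[Proof of Theorem \ref{thm:count}]
It suffices to bound the cardinality of an arbitrary finite set $\cS$ of models as in the statement.

\emph{Step 1. Perturbing the boundary.} Fix $G_0\in|H|$. Since $\cS$ is finite, we can choose an ample $\bR$-divisor $A\ge0$ with the following two properties.
\begin{itemize}
\item The pair $(Y,(B+cG_0+2A)_Y)$ is klt for every $Y\in\cS$.
\item The big divisor $J=K_X+B+cH+A$ is nonzero on every nonzero element of $N_1(X)_\bQ$.
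\end{itemize}
Indeed, take effective ample divisors that span $N^1(X)_\bR$ and give them small, very general positive coefficients.

Set $B'=B+\frac c2G_0+A$. Then $J\sim_\bR K_X+B'+\frac c2H$. For any $0\le G\sim_\bR H$, the divisor $B'+\frac c2G$ is the average of $B+cG_0+2A$ and $B+cG$. So every $Y\in\cS$ is $(B',\frac c2)$-mild. By Lemma \ref{lem:mild}(2), the same holds for every model in a $J$-MMP starting from $Y$.

Let $\cW$ be the set of primitive $\gamma\in\Lambda$ with $J\cdot\gamma<0$ and $\|\gamma\|\le2(2n/c)^{2n+1}$, and let $M=\#\cW$. Since $J$ is big, every $J$-negative extremal contraction of a $(B',\frac c2)$-mild model is birational. By Theorem \ref{thm:rays}, its class lies in $\cW$. Lemma \ref{lem:lattice} gives
\begin{equation}\label{eq:M}
M+1\le\left(1+4n(2n/c)^{2n+1}\sqrt{de}\right)^\rho\le\Omega^\rho.
\end{equation}

For $\gamma\in\cW$, define a linear form on $N^1(X)_\bR$ by
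\[
u_\gamma(P)=-\frac{P\cdot\gamma}{J\cdot\gamma}.
\]
Thus $u_\gamma(P)$ is the unique $u$ for which $P+uJ$ vanishes on $\gamma$. No two elements of $\cW$ are proportional, so these forms are nonzero and pairwise distinct. Call $P$ \emph{general} if the numbers $u_\gamma(P)$ are nonzero and pairwise distinct. The \emph{type} of a general $P$ consists of the signs of these numbers and the ordering they induce on $\cW$.

The types correspond to the regions of an arrangement of at most $\binom{M+1}2$ hyperplanes in $\bR^\rho$. An arrangement of $k$ hyperplanes has at most $\sum_{i\le\rho}\binom ki\le(k+1)^\rho$ regions. So there are at most $(M+1)^{2\rho}$ types.

\emph{Step 2. Running the MMP.} Let $Y\in\cS$. Choose a general $P$ such that $P_Y$ is ample, and set $L_u=P+uJ$. We construct a $J$-MMP
\[
Y=Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_k
\]
and numbers $0=t_0<t_1<\dots<t_k<t_{k+1}=\infty$ with the following properties.
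\begin{enumerate}
\item[(a)] The class $L_u$ is ample on $Y_i$ for $t_i<u<t_{i+1}$.
\item[(b)] For $1\le i\le k$, the contraction $Y_{i-1}\to Z_i$ of the $i$-th step has class $\gamma_i\in\cW$ with $u_{\gamma_i}(P)=t_i$. On both $Y_{i-1}$ and $Y_i$, the class $L_{t_i}$ is the pullback of an ample class on $Z_i$.
\end{enumerate}

Suppose that $Y_i$ has been constructed and that $L_u$ is ample on it for $u$ slightly larger than $t_i$. This holds for $i=0$. If $J$ is nef on $Y_i$, we stop. Otherwise, let $t_{i+1}$ be the largest $u$ for which $L_u$ is nef on $Y_i$.

The class $L_{t_{i+1}}$ vanishes on a nonzero $J$-negative face of $\overline{\mathrm{NE}}(Y_i)$. Every extremal ray of this face has a class $\gamma\in\cW$ with $u_\gamma(P)=t_{i+1}$. Since $P$ is general, the face is a single ray. By the base point free theorem, $L_{t_{i+1}}$ is the pullback of an ample class under the contraction of this ray. Let $Y_{i+1}$ be the resulting divisorial contraction or flip. In either case, $L_u$ is ample on $Y_{i+1}$ for $u$ slightly larger than $t_{i+1}$. The process stops after at most $M$ steps, because the $t_i$ are distinct.

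On $Y_k$ the divisor $J$ is nef and big, hence semiample. It is nonzero on every curve by the choice of $A$, so it is ample. Thus $Y_k$ is the ample model of $J_Y$. The members of $\cS$ have the same exceptional divisors, so they are isomorphic in codimension one. Their ample models therefore agree, by the negativity lemma. In other words, the last model $Y_k$ is the same for all $Y\in\cS$.

Let $\cD\subseteq\cW$ be the set of classes of the divisorial steps. It has fewer than $\rho$ elements, so there are at most $(M+1)^\rho$ possibilities for $\cD$.

\emph{Step 3. Recovering $Y$.} We claim that $Y$ is determined by $\cD$ and the type of $P$.

The type tells us which $\gamma\in\cW$ have $u_\gamma(P)>0$, and in which order these values occur. For such a $\gamma$, let $Y^-$ and $Y^+$ be the models $Y_i$ that (a) assigns to $u$ slightly smaller and slightly larger than $u_\gamma(P)$. For the largest of these values, $Y^+$ is the common last model. For the smallest, $Y^-=Y$. It is therefore enough to recover $Y^-$ from $Y^+$, $\gamma$ and $\cD$. There are three cases.

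\emph{Case 1: $\gamma\in\cD$.} Then $Y^-\to Y^+$ contracts a prime divisor $E$, and $E\cdot\gamma<0$. Every other divisor contracted by $X\dashrightarrow Y^+$ is already contracted on $Y^-$, so it has degree zero on $\gamma$. Hence $Y^+$ and $\gamma$ determine $E$. Since $-E$ is ample over $Y^+$, we have
\[
Y^-=\mathrm{Proj}_{Y^+}\bigoplus_{m\ge0}\{h\in\cO_{Y^+}\mid\ord_E(h)\ge m\}.
\]

\emph{Case 2: $\gamma\notin\cD$, and no curve on $Y^+$ has class in $\bR\gamma$.} Then $\gamma$ is not the class of a flipping step either, since the flipped curves would have class in $\bR\gamma$. By (b) and the generality of $P$, the number $u_\gamma(P)$ is none of the $t_i$. So $Y^-=Y^+$.

\emph{Case 3: $\gamma\notin\cD$, and some curve on $Y^+$ has class in $\bR\gamma$.} Then $L_{u_\gamma(P)}$ is not ample on $Y^+$. By (a), we have $u_\gamma(P)=t_i$ for some $i$. Hence $\gamma=\gamma_i$, and $Y^-\dashrightarrow Y^+$ is a flip over $Z_i$. By (b), the fibration $Y^+\to Z_i$ contracts exactly the curves with class in $\bR\gamma$. It is therefore determined by $Y^+$ and $\gamma$. Finally, $Y^-$ is the unique small modification of $Z_i$ on which $-J$ is relatively ample.

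This proves the claim. Together with \eqref{eq:M}, it gives
\[
\#\cS\le(M+1)^{2\rho}\cdot(M+1)^\rho\le\Omega^{3\rho^2}.\qedhere
\]
\end{proof}

\subsection{Examples}\label{ss:examples}

\begin{expl}\label{ex:blowup}
Let $X_0\subseteq\bP^{n+1}$ be a smooth hypersurface of degree $n+3$. Let $\pi\colon X\to X_0$ be the blowup of $k$ distinct points, with exceptional divisors $E_1,\dots,E_k$. The ideal of the points is generated in degree at most $k$. So $H=(k+1)\pi^*\cO(1)-\sum E_i$ is very ample, and $d\le(n+3)(k+1)^n$. Any subset of the $E_i$ can be contracted by steps of a $K_X$-MMP. This gives $2^k\ge\exp(d^{1/n}/C)$ models, and an MMP of length $k$.
\end{expl}

\begin{expl}
Let $X\subseteq(\bP^1)^4$ be a general hypersurface of multidegree $(2,2,2,2)$. The projections define birational involutions $\iota_1,\dots,\iota_4$. By \cite{CO15}, the automorphism group of $X$ is trivial, and $g=\iota_1\iota_2$ acts on $N^1(X)$ as a unipotent element of infinite order. The maps $g^j\colon X\dashrightarrow X$ for $1\le j\le k$ are thus distinct minimal models.

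The classes $(g^{\pm j})^*H$ grow polynomially in $j$. So there is an $m$, bounded by a polynomial in $k$, such that $D_j=m(g^j)^*H$ has $D_j-H$ big for all $j\le k$. The degrees of the $D_j$ are also bounded by a polynomial in $k$. Hence the number of models in Corollary \ref{main:CY} can grow like a positive power of $N$, even for a fixed $X$.
\end{expl}

\appendix

\section{The discriminant in terms of the degree}

Here we prove the estimate used to pass from the first bound in Theorem \ref{main:models} to the second.

\begin{prop}\label{prop:disc}
We have $\rho\le b_2(X)\le(2d)^C$ and $\log e\le(2d)^C$.
\end{prop}

We use the effective triangulation theorem, see \cite[Theorem 5.43]{BPR06}. It says the following. Let a compact semi-algebraic subset of $\bR^k$ and a closed semi-algebraic subset of it be described by $s$ polynomials of degree at most $\delta\geq 2$. Then the pair has a triangulation with at most $(s\delta)^{a}$ simplices, where $a$ depends only on $k$.

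\begin{proof}
A general projection embeds $X$ in $\bP^{2n+1}$ with hyperplane class $H$. There $X$ is cut out, as a set, by $2n+2$ forms of degree $d$. Let $S\subseteq X$ be a smooth linear section of dimension two.

Embed $\bP^{2n+1}$ in the real vector space of Hermitian matrices by $z\mapsto(z_i\bar z_j/|z|^2)_{i,j}$. The image is defined by equations of degree at most two. If $F$ is a form of degree $\delta$, then $|F(z)|^2/|z|^{2\delta}$ is a polynomial of degree $\delta$ in the matrix entries. Hence the pair $(X,S)$ has a triangulation with $\nu\le(2d)^C$ simplices. In particular, $b_2(X)\le\nu$.

The simplicial coboundary matrices have entries $0,\pm1$. By Cramer's rule, the space of rational $2$-cocycles is spanned by integral cocycles with entries of absolute value at most $\nu!$. Among these, choose $\alpha_1,\dots,\alpha_{b_2}$ whose classes form a basis of $H^2(X,\bQ)$.

The fundamental cycle of $S$ is a sum of at most $\nu$ oriented simplices. The simplicial formula for the cup product therefore gives
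\[
|\alpha_i\cdot\alpha_j\cdot H^{n-2}|=|(\alpha_i\cup\alpha_j)[S]|\le\nu(\nu!)^2.
\]
The classes of the $\alpha_i$ span a sublattice of finite index in $H^2(X,\bZ)/\mathrm{torsion}$. So the determinant of this matrix is a nonzero multiple of $e$. It follows that $e\le\nu!\,(\nu(\nu!)^2)^\nu$, and hence $\log e\le4\nu^3$.
\end{proof}

\end{document}
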